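\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Ancient flows of higher multiplicity]{Asymptotics of ancient mean curvature flows with a cylindrical blow-down of arbitrary multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study embedded ancient solutions to Mean Curvature Flow whose blow-down converges smoothly to a round cylinder with any finite multiplicity. We show that each of them follows one convex noncollapsed ancient solution in all of space-time, up to a time shift that grows more slowly than any power. This comes from a rigidity theorem for weak set flows, which assumes no regularity and no area bound. In multiplicity one it gives a short proof, without spectral analysis, of the convexity and noncollapsing theorem of Bamler and Lai.
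\end{abstract}

\maketitle

\section{Introduction}

\subsection{Ancient solutions}
A solution $M_t\subset\R^{n+1}$ to Mean Curvature Flow (MCF) is \emph{ancient} if it is defined for all sufficiently negative times. Its \emph{blow-down} is the limit of $|t|^{-1/2}M_t$ as $t\to-\infty$. Fix $k,m\ge1$ with $k+m=n$, and write $x=(y,w)\in\R^k\times\R^{m+1}$. We are interested in solutions whose blow-down is the cylinder
\[
\Sigma=\{|w|^2=2m\}.
\]

Angenent, Daskalopoulos and Sesum \cite{ADS1} found the asymptotics of the compact noncollapsed solutions with $O(1)\times O(n)$ symmetry, and proved uniqueness in \cite{ADS2}. The noncompact case with $k=1$ goes back to Brendle and Choi \cite{BC}. For $k=1$ the noncollapsing assumption was removed by Choi, Haslhofer, Hershkovits and White \cite{CHH,CHHW}. Bamler and Lai \cite{BL1,BL2} then treated all $k$; see also \cite{CH}. They proved that an ancient unit-regular integral Brakke flow whose blow-down is $\Sigma$ \emph{with multiplicity one} is convex and noncollapsed. Moreover, up to a Euclidean factor, it is a shrinking cylinder, an ancient oval, a bowl or a flying wing. This resolved the Mean Convex Neighborhood Conjecture.

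Embeddedness does not force multiplicity one at $t=-\infty$. The translating catenoids \cite{CSS} have multiplicity two, and the translators of D\'avila, del Pino and Nguyen \cite{DDN} have multiplicity three. In such a flow the sheets may be joined outside the parabolic region $|x|=O(\sqrt{|t|})$, and the local regularity theorem says nothing about the curvature there. We will show that the asymptotics are nevertheless those of a convex solution.

\subsection{Weak set flows and noncollapsed flows}
We use the following weak notion of solution.

\begin{definition}\label{def-weak}
A closed set $S\subset\R^N\times\R$ is a \emph{weak set flow} if the following holds. Whenever $f$ is smooth and its restriction to $S\cap\{t\le t_0\}$ has a local maximum at $(X_0,t_0)\in S$, one has
\begin{equation}\label{eq-weak}
f_t\ge\Delta f-D^2f(\mathbf e,\mathbf e)\quad\text{at }(X_0,t_0)
\end{equation}
for some unit vector $\mathbf e$, which is parallel to $\nabla f$ if $\nabla f\neq0$.
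\end{definition}

The closed space-time track of a proper smooth ancient flow is a weak set flow, and so is the support of an ancient integral Brakke flow. Hausdorff limits of weak set flows are weak set flows, and a weak set flow stays in the level set flow of any of its time slices $S_t$. See \cite{Il,AS,HW}. It is immediate from \eqref{eq-weak} that $S\times\R$ is a weak set flow whenever $S$ is.

A smooth domain with outer normal $\nu$ and mean curvature $H>0$ is \emph{$\alpha$-noncollapsed} if it has interior and exterior tangent balls of radius $\alpha/H$ at each boundary point. Equivalently,
\begin{equation}\label{eq-nc}
2\alpha\,|\langle X'-X,\nu(X)\rangle|\le H(X)\,|X'-X|^2
\end{equation}
for all boundary points $X,X'$. A flow of mean convex domains $K_t$ has an \emph{arrival time} $u$, defined by $K_t=\{u\ge t\}$. Where the flow is smooth,
\begin{equation}\label{eq-arrival}
\nabla u=-\nu/H,\qquad \Delta u-D^2u(\nu,\nu)=-1 .
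\end{equation}
The arrival time of the shrinking cylinder is $u_0=-|w|^2/2m$.

By a \emph{model flow} we mean an ancient noncollapsed flow of convex sets $K_t$ that sweeps out $\R^{n+1}$, is smooth until it becomes extinct, and has blow-down $\Sigma$. We denote its arrival time by $u_K$. The model flows are listed in \cite{BL2}, but the proofs of our two theorems do not use this list.

\subsection{Flows that converge to the cylinder with multiplicity}
A \emph{cylindrical sheet} is a smooth solution to MCF of the form
\[
\Gamma_t=\bigl\{(y,r(y,\omega,t)\,\omega):\ \omega\in S^m,\ |y|<L(t)\sqrt{|t|}\bigr\},\qquad t\ll0,
\]
such that $L(t)\to\infty$ and $|t|^{-1/2}\Gamma_t\to\Sigma$ locally smoothly as $t\to-\infty$. Let $Q_r=\{|y|\le r,\ |w|\le r\}$. We say that $S$ \emph{converges smoothly to $\Sigma$ with multiplicity $q$} if there are $q$ disjoint cylindrical sheets whose union agrees with $S_t$ in $Q_{L\sqrt{|t|}}$, for every $L$ and all $t\le t_L$.

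\begin{theorem}\label{thm-main}
Let $S$ be an embedded ancient solution to MCF, or any weak set flow, that converges smoothly to $\Sigma$ with finite multiplicity. Then there is a model flow $K$ such that for every $\eps>0$
\[
|u_K(x)-t|\le C_\eps\,(1+|x|^2+|t|)^{\eps}\qquad\text{for all }(x,t)\in S .
\]
\end{theorem}

The hypothesis concerns only the parabolic region. The conclusion holds everywhere, including at the tips and at any necks or singularities of $S$.

We derive Theorem \ref{thm-main} from a result in which $S$ need not be smooth anywhere. Given a sheet $\Gamma$, let $d_L(t)$ be the least $d$ such that each of the sets $S_t\cap Q_{L\sqrt{|t|}}$ and $\Gamma_t\cap Q_{L\sqrt{|t|}}$ lies within distance $d$ of both $S_t$ and $\Gamma_t$.

\begin{theorem}\label{thm-thin}
Let $S$ be a weak set flow, $\Gamma$ a cylindrical sheet, and $0\le a<\frac12$. Suppose that $d_L(t)=O(|t|^{a-1/2})$ as $t\to-\infty$, for every $L$.
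\begin{enumerate}
\item[(i)] There is a model flow $K$ with $|u_K(x)-t|\le C(1+|x|^2+|t|)^a$ on $S$. In particular, if $a=0$, then $S$ lies between two time translates of $K$.
\item[(ii)] If $d_L(t)=o(|t|^{-1/2})$ for every $L$, then there is a model flow $K$ with $u_K(x)=t$ on $S$.
\end{enumerate}
\end{theorem}

The rate in (ii) is sharp, as the union of two time translates of a model flow shows. Theorem \ref{thm-main} extends the asymptotics of \cite{ADS1} to all multiplicities.

\begin{corollary}\label{cor}
Let $S$ and $K$ be as in Theorem \ref{thm-main}.
\begin{enumerate}
\item[(i)] {\bf Parabolic region:} In $Q_{L\sqrt{|t|}}$, every sheet of $S_t$ is within distance $O(|t|^{\eps-1/2})$ of $\pd K_t$. After rescaling, the sheets and $\pd K_t$ therefore agree to all orders in $1/\log|t|$.
\item[(ii)] {\bf Diameter:} If $K$ is compact, then $S_t$ is compact and
\[
\max_{S_t}|x|\le(1+o(1))\sqrt{2|t|\log|t|}\qquad(t\to-\infty).
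\]
\end{enumerate}
\end{corollary}

In multiplicity one $d_L=0$, and Theorem \ref{thm-thin}(ii) says that $S_t\subset\pd K_t$. For Brakke flows this case is the convexity and noncollapsing part of \cite[Theorem 1.2]{BL2}, and only its proof is new. The new results are those for higher multiplicity and for general weak set flows. They stop short of a classification: we locate $S$, but do not describe how its sheets are joined. We also do not know whether one can take $\eps=0$ in Theorem \ref{thm-main}, or weaken its hypothesis to convergence of varifolds.

\subsection{Outline of the paper}
We do not estimate the curvature of $S$. We instead build noncollapsed flows that follow it. Suppose such a flow is within time shift $e$ of $S$ at some scale. At the next smaller scale we deform it, in the parabolic region only, so that it agrees with $\Gamma$. The new flow is still noncollapsed. It is within time shift about $e$ of $S$, and much closer than that in the parabolic region. A local comparison principle then shows that it stays much closer near the origin at all later times. Thus the error contracts at each step.

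The comparison principle is proved in section \ref{sec-comparison}. Its barrier is a sup-convolution with variable radius, a device due to Caffarelli \cite{Ca}. Section \ref{sec-apriori} collects estimates for noncollapsed flows, based on Haslhofer and Kleiner \cite{HK}. The iteration is carried out in section \ref{sec-tracking}. We work in one more dimension there to keep the comparison flows smooth, in the spirit of elliptic regularization \cite{Il}. In section \ref{sec-decay} we control the drift of the time shift, and in section \ref{sec-proofs} we prove the main results. The deformation itself is constructed in section \ref{sec-gluing}.

\section{A local comparison principle}\label{sec-comparison}

The next lemma needs no lower bound on $|\nabla u|$. It therefore remains effective however large the curvature of the level sets of $u$ becomes.

\begin{lemma}\label{lem-comparison}
Given $N\ge2$ and $\Lambda\ge1$ there is $\mu\in(0,1)$ with the following property. Let $L\ge1$, $t_1<t_2\le t_1+2$ and $0\le E_0\le E_1\le\frac1{100}$. Let $S\subset\bar B_L\times[t_1,t_2]\subset\R^N\times\R$ be compact and satisfy Definition \ref{def-weak} at its points with $|X|<L$ and $t>t_1$. Suppose that for each $(X,t)\in S$:
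\begin{enumerate}
\item[(a)] on $B(X,1/\Lambda)$ the function $u$ is smooth, has no critical point, solves \eqref{eq-arrival}, and satisfies $|\nabla u|+|D^2u|\le\Lambda$;
\item[(b)] $|u(X)-t|\le E_1$, and $|u(X)-t|\le E_0$ if $t=t_1$.
\end{enumerate}
Then $|u(0)-t|\le50\,(E_0+e^{-\mu L}E_1)$ whenever $(0,t)\in S$.
\end{lemma}

\begin{proof}
We may assume $E_1>0$. Set
\[
\psi=2e^{t-t_1}\Bigl(E_0+E_1e^{\mu(\sqrt{1+|X|^2}-L)}\Bigr),\qquad c=\frac{\psi}{2\Lambda}.
\]
Then $0<\psi\le1$, $\psi_t=\psi$, $|\nabla\psi|\le\mu\psi$ and $|D^2\psi|\le2\mu\psi$. For $\sigma=\pm1$ consider
\[
\Phi(X,P,t)=\sigma\bigl(t-u(P)\bigr)-\frac{|X-P|^2}{4N}-\psi(X,t)
\]
on the compact set where $(X,t)\in S$ and $|X-P|\le c(X,t)$. It suffices to show that $\Phi\le0$, and then to take $P=X=0$.

Since $|u(P)-u(X)|\le\psi/2$, we have $\Phi\le0$ if $t=t_1$ or $|X|=L$. Suppose that $\Phi$ has a positive maximum at $(X_0,P_0,t_0)$. Put $g=|\nabla u(P_0)|$ and $\nu=-\nabla u(P_0)/g$. Maximality in $P$ gives
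\begin{equation}\label{eq-lagrange}
P_0=X_0+\sigma d\,\nu,\qquad 0<d\le2Ng .
\end{equation}

\emph{Case 1: $d<c(X_0,t_0)$.} If $\sigma=1$, maximality in $P$ gives $D^2u(P_0)\ge-I/2N$, which contradicts \eqref{eq-arrival}. If $\sigma=-1$, use $f=\Phi(\cdot,P_0,\cdot)$ in \eqref{eq-weak}. We have $f_t=-1-\psi$, while $\Delta f-D^2f(\mathbf e,\mathbf e)\ge-\frac12-2N\mu\psi$ for every unit vector $\mathbf e$. This is a contradiction once $2N\mu\le1$.

\emph{Case 2: $d=c(X_0,t_0)$.} Let $\beta=2Ng$ and $h=d/\beta$, so that $0<h\le1$ by \eqref{eq-lagrange}. Define
\[
\mathbf n(X)=\frac{X-X_0+\beta\nu}{|X-X_0+\beta\nu|},\qquad T(X,t)=X+\sigma c(X,t)\,\mathbf n(X).
\]
Then $T(X_0,t_0)=P_0$, and
\[
f(X,t)=\Phi(X,T(X,t),t)=\sigma\bigl(t-u(T)\bigr)-\tilde\psi,\qquad\tilde\psi=\psi+\frac{c^2}{4N},
\]
has a local maximum on $S$ at $(X_0,t_0)$. Let $\Pi$ be the projection onto $\nu^\perp$. At this point
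\[
DT=I+\sigma h\Pi+\sigma\,\nu\otimes\nabla c,\qquad\nu\cdot D^2T=\sigma\bigl(D^2c-c\beta^{-2}\Pi\bigr).
\]
Using $gc\beta^{-2}=h/2N$ and $g\le\Lambda$, we find
\begin{align*}
f_t&=\sigma+gc_t-\tilde\psi_t\le\sigma-\psi/2,\\
\nabla f&=\sigma g\nu+g\nabla c-\nabla\tilde\psi,\\
D^2f&=-\sigma\,DT^{\top}D^2u\,DT-\frac h{2N}\Pi+gD^2c-D^2\tilde\psi .
\end{align*}
Below, $C$ depends only on $N$ and $\Lambda$. Since $\psi=2\Lambda c=4N\Lambda hg$, we have $|\nabla f-\sigma g\nu|\le C\mu hg$. So for small $\mu$ the gradient is nonzero, and its direction $\mathbf e$ is within $C\mu h$ of $\pm\nu$. Also $|D^2f|\le C$, and the trace of $D^2u$ over $\nu^\perp$ equals $-1$. Hence
\begin{align*}
\Delta f-D^2f(\mathbf e,\mathbf e)&\ge\sigma(1+\sigma h)^2-\frac h2-C\mu(h+\psi)\\
&\ge\sigma+\frac h2-C\mu(h+\psi).
\end{align*}
For small $\mu$ this exceeds $f_t$, contradicting \eqref{eq-weak}.
\end{proof}

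\section{A priori estimates}\label{sec-apriori}

Let $S$, $\Gamma$ and $a$ be as in Theorem \ref{thm-thin}. We add a variable $z$, write $X=(x,z)\in\R^{n+2}$ and $Y=(y,z)$, and identify $S$ and $\Gamma$ with their products with the $z$-axis. From now on $Q_r=\{|Y|\le r,\ |w|\le r\}$. Unless we say otherwise, $C$ and $c$ are positive constants that depend only on $n$.

At early times $\Gamma$ is mean convex in the parabolic region, so it has an arrival time $u_\Gamma$ there. As $\rho\to\infty$, the functions $\rho^{-2}u_\Gamma(\rho\,\cdot)$ converge to $u_0$ locally smoothly in $\{w\ne0\}$.

Any Hausdorff limit of parabolic blow-downs of $S$ is a weak set flow that lies in $\{u_0=t\}$ for $t<0$, and hence for all $t$. Thus for every $L$
\begin{equation}\label{eq-rough}
|u_0(X)-t|=o(\rho^2)\quad\text{on }S\cap\bigl(Q_{L\rho}\times[-L\rho^2,L\rho^2]\bigr)\qquad(\rho\to\infty).
\end{equation}

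\subsection{Noncollapsed flows}
We use three known facts about smooth compact flows.
\begin{enumerate}
\item[(N1)] Being $\alpha$-noncollapsed is preserved by MCF \cite{An}.
\item[(N2)] If an $\alpha$-noncollapsed flow exists on $[t-r^2,t]$ and $H(X,t)\le1/r$, then $|\nabla^jA|(X,t)\le C(j,\alpha,n)\,r^{-j-1}$ for all $j\ge0$ \cite[Theorem 1.8]{HK}.
\item[(N3)] Consider $\alpha$-noncollapsed flows on $[-T_i,0]$, with $T_i\to\infty$, that pass through the origin at time $0$ with bounded mean curvature there. Then a subsequence converges locally smoothly on $(-\infty,0]$ to an $\alpha$-noncollapsed flow of convex sets \cite[Theorem 1.12]{HK}.
\end{enumerate}

A \emph{comparison flow} is a smooth flow of compact $\frac12$-noncollapsed domains $D_t\subset\R^{n+2}$, $t_0\le t\le t_1$. We extend its arrival time $u$ continuously, by $t_0$ outside $D_{t_0}$ and by $t_1$ in $D_{t_1}$.

The tangential, mixed and normal components of $D^2u$ are $-A/H$, $\nabla H/H^2$ and $-H_t/H^3$. By (N2), therefore,
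\begin{equation}\label{eq-hessian}
|D^2u|\le C(b)\quad\text{at points where }H\sqrt{t-t_0}\ge b>0 .
\end{equation}
If $H$ is also bounded above, (N2) bounds all derivatives of $u$.

For a lower bound on $H$, suppose that $X\in\pd D_t$ has $|w|<r$. Then
\begin{equation}\label{eq-wall}
D_t\cap\{|w|=r,\ |Y-Y(X)|\le4r\}=\emptyset\quad\Longrightarrow\quad H(X)\ge\frac1{4r}.
\end{equation}
Indeed, otherwise $D_t$ would contain a ball of radius $2r$ with $X$ on its boundary, and this ball would meet the excluded set.

\subsection{The parameters}
Let $\theta=1/16$. We will fix a large number $R$ and an integer $p\ge1$ in \eqref{eq-choice} below. Put $\lambda=\theta^{2p}/16$.

Let $\delta(\rho)$ be a positive nondecreasing function such that $\rho^{-2a}\delta(\rho)$ is nonincreasing and, for all $\rho\ge\rho_*$ and $-4\rho^2\le t\le-\lambda\rho^2$,
\begin{equation}\label{eq-delta}
\text{$S_t\cap Q_{R\rho}$ and $\Gamma_t\cap Q_{R\rho}$ lie within $\delta(\rho)/\rho$ of both $S_t$ and $\Gamma_t$.}
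\end{equation}
By hypothesis we can take $\delta=A\rho^{2a}$ for some $A>0$. In the situation of Theorem \ref{thm-thin}(ii) we can take any positive constant. The threshold $\rho_*$ may depend on $S$, $\Gamma$, $R$, $p$ and $\delta$. We will increase it finitely many times, and we only consider scales $\rho\ge\rho_*$.

\begin{definition}
A comparison flow is \emph{confined} at scale $\rho$ if it exists on $[-\rho^2,2\rho^2]$ and $D_{-\rho^2}$ is disjoint from $\{|Y|\le R\rho,\ u_0=-\frac32\rho^2\}$. It \emph{tracks $S$ at scale $\rho$ with error $e$} if in addition
\[
|u-t|\le e\quad\text{on }S\cap\bigl(Q_{R\rho/4}\times[-\tfrac12\rho^2,\rho^2]\bigr).
\]
\end{definition}

\subsection{Derivative estimates}
If $D_t$ is confined at scale $\rho$, then \eqref{eq-wall} and \eqref{eq-hessian} give
\begin{equation}\label{eq-bounds}
\rho^{-1}|\nabla u|+|D^2u|\le C
\end{equation}
at all points with $|Y|\le\frac34R\rho$, $u_0>-\frac32\rho^2$ and $-\frac78\rho^2\le u<2\rho^2$.

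Suppose now that $(X,t)\in S\cap(Q_{R\rho/2}\times[-\frac12\rho^2,\rho^2])$ and $|u(X)-t|\le\rho^2/100$. By \eqref{eq-rough} and continuity, \eqref{eq-bounds} holds on a ball $B(X,c\rho)$. So hypothesis (a) of Lemma \ref{lem-comparison} holds after rescaling to $\rho=1$, with $\Lambda=\Lambda(n)$. We take $\Lambda$ so large that, after the same rescaling, (a) also holds for $u_\Gamma$ at points with $|Y|\le R$ and $-2\le u_0\le-\frac18$. Let $\mu$ be the corresponding constant for $N=n+2$, and put
\[
\kappa=e^{-\mu R/8}.
\]
Applying Lemma \ref{lem-comparison} on balls of radius $R\rho/8$ gives the following.

\begin{lemma}\label{lem-forward}
Let $D_t$ be confined at scale $\rho$. Suppose that $|u-t|\le E_1\le\rho^2/100$ on $S\cap(Q_{R\rho/2}\times[-\frac12\rho^2,\rho^2])$, and that $|u-t|\le E_0$ on the part of this set where $t=-\frac12\rho^2$. Then $D_t$ tracks $S$ at scale $\rho$ with error $50(E_0+\kappa E_1)$.
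\end{lemma}

\begin{lemma}\label{lem-close}
Let $D_t$ track $S$ at scale $\rho$ with error $e\le\rho^2/100$. Then
\begin{equation}\label{eq-close}
|u-u_\Gamma|\le e+\Lambda\delta(\rho)\quad\text{on }\{|Y|\le\tfrac15R\rho,\ -\tfrac14\rho^2\le u_0\le-2\lambda\rho^2\}.
\end{equation}
If $\rho\to\infty$ and $e/\rho^2\to0$, then $\rho^{-2}u(\rho\,\cdot)\to u_0$ uniformly on $\{|Y|\le R/5,\ u_0\ge-\frac14\}$. The convergence is smooth on compact subsets of the interior of this set on which $w\ne0$.
\end{lemma}

\begin{proof}
Each point of the set in \eqref{eq-close} lies on some $\Gamma_t$. By \eqref{eq-delta} it is within $\delta/\rho$ of a point of $S_t$, near which $|\nabla u|\le\Lambda\rho$. This proves \eqref{eq-close}.

Since $d_L(t)=o(\sqrt{|t|})$ for every $L$, the same argument gives uniform convergence away from any neighborhood of the axis $w=0$. The gradient bound in \eqref{eq-bounds} extends it to the axis. The Hessian bound then gives convergence in $C^1$. Away from the axis the rescaled mean curvature is therefore bounded, and (N2) gives smooth convergence.
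\end{proof}

\subsection{The choice of $R$ and $p$}
Propositions \ref{prop-step} and \ref{prop-decay} below hold with a constant $C_0\ge1$ that depends only on $n$. Let $\gamma=a+\frac12$, so that $2a<\gamma<1$. We fix $R$ and $p$ such that
\begin{equation}\label{eq-choice}
C_0\kappa\le\theta^3,\qquad C_0(R\theta^p+\kappa)\le\theta^{\gamma p},\qquad R\theta^p\le\tfrac14 .
\end{equation}
To do so, let $p$ be the least integer with $4C_0R\,\theta^{(1-\gamma)p}\le1$. Then $\theta^{\gamma p}$ is bounded below by a negative power of $R$, while $\kappa$ decays exponentially in $R$. So \eqref{eq-choice} holds for large $R$.

\section{Tracking the flow across scales}\label{sec-tracking}

The goal of this section is the following proposition.

\begin{prop}\label{prop-track}
For every $\bar\rho\ge\rho_*$ there is a comparison flow that tracks $S$ at scale $\bar\rho$ with error $C\delta(\bar\rho)$ and satisfies $|\pd_zu|\le1/\bar\rho$.
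\end{prop}

\subsection{Admissible flows}
We will restart our flows many times, so we need them to stay smooth. Let $\eta>0$ be small and $\ell$ large, and consider the conditions
\begin{equation}\label{eq-adm}
\begin{gathered}
D_t\text{ is $\alpha$-noncollapsed},\qquad|\nu_z|\le\beta_1\eta H,\\
\langle X+\ell\mathbf e_z,\nu\rangle+2tH\ge\beta_2\eta\ell H .
\end{gathered}
\end{equation}
We call a flow \emph{admissible} if they hold with $\alpha\ge\frac12$, $\beta_1\le2$ and $\beta_2\ge1/(2n+4)$.

The functions $H$, $\nu_z$ and $\langle X,\nu\rangle+2tH$ all solve $f_t=\Delta f+|A|^2f$; the last one was used by Smoczyk \cite{Sm}. By (N1) and the maximum principle, \eqref{eq-adm} is preserved by MCF. Its last inequality bounds $H$, and hence $|A|$, as long as $2t<\beta_2\eta\ell$.

We will start at a large scale $\rho_0$, and take $\ell$ so large that admissible flows are smooth up to time $8\rho_0^2$. We regard them as comparison flows with $t_1=4\rho_0^2$. Their arrival times satisfy $|\pd_zu|\le2\eta$.

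\begin{lemma}\label{lem-start}
Given $\eps>0$, let $\rho_0$ be large, then $\eta$ small, and then $\ell$ large. There is a flow that satisfies \eqref{eq-adm} with $(\alpha,\beta_1,\beta_2)=(1,\frac32,\frac1{n+2})$ and tracks $S$ at scale $\rho_0$ with error $\eps\rho_0^2$.
\end{lemma}

\begin{proof}
Put $\zeta=\eta/\ell\le1$. At time $-\rho_0^2$ take the ellipsoid
\[
|w|^2+\zeta\bigl(|y|^2+(z+\ell)^2\bigr)\le2m\rho_0^2+\eta\ell .
\]
Its normal is $\nu=G^{-1}(\zeta y,w,\zeta(z+\ell))$, where $G$ normalizes the length. We have $m/G\le H\le(n+1)/G$. The ellipsoid is convex and contains a tangent ball of radius $G$ at each boundary point, so it is $1$-noncollapsed. Moreover,
\[
\frac{|\nu_z|}H\le\zeta|z+\ell|\le\sqrt{\eta^2+2m\rho_0^2\eta/\ell},\qquad
\frac{\langle X+\ell\mathbf e_z,\nu\rangle}H\ge\frac{\eta\ell}{n+1}.
\]
This gives \eqref{eq-adm} for large $\ell$.

As $\eta\to0$ the ellipsoids converge locally to $\{u_0\ge-\rho_0^2\}$, so their flows are confined at scale $\rho_0$. As in the proof of \eqref{eq-rough}, any limit of the tracks of their boundaries lies in $\{u_0=t\}$. Since $u$ is continuous, it follows that $u\to\max(u_0,-\rho_0^2)$ locally uniformly. Now use \eqref{eq-rough}.
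\end{proof}

\subsection{Passing to the next scale}
We state the gluing lemma at unit scale. Under rescaling, $\eta$ and $\ell$ behave like lengths.

\begin{lemma}\label{lem-glue}
There is $\eps_1=\eps_1(n)>0$ with the following property. Let $D_t$ be an admissible flow that exists on $[-5,1]$, with $\eta R\le\eps_1$ and
\[
|u-u_0|\le\eps_1\quad\text{on }\{z=0,\ |y|\le3R,\ u_0\ge-4\}.
\]
Let $h=h(x)$ be smooth on $\{|y|\le3R,\ -2\le u_0\le-\frac12\}$, with $|h|\le E$ and $E+\|h\|_{C^3}\le\eps\le\eps_1$. Then there is a smooth compact domain $D'$ such that:
\begin{enumerate}
\item[(i)] $D_{-1+E}\subset D'\subset D_{-1-E}$;
\item[(ii)] $u+h=-1$ on $\pd D'\cap\{|Y|\le R,\ u_0\ge-4\}$;
\item[(iii)] $D'$ satisfies \eqref{eq-adm} with $t=-1$, and with constants $\alpha,\beta_1,\beta_2$ that differ from those of $D_t$ by at most $C\eps+C(n,\eta)/\ell$.
\end{enumerate}
\end{lemma}

The proof is given in section \ref{sec-gluing}.

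\begin{prop}\label{prop-step}
There is $\eps_2>0$ with the following property. Let $D_t$ be admissible and track $S$ at scale $\rho$ with error $e$, where $\theta\rho\ge\rho_*$. Assume that
\[
E:=e+\Lambda\delta(\rho)\le\eps_2\rho^2,\qquad2\eta R\rho\le\delta(\rho).
\]
Then there is a flow $D'_t$, starting at time $-(\theta\rho)^2$, whose constants in \eqref{eq-adm} differ from those of $D_t$ by at most $C\sqrt{E/\rho^2}+C(n,\eta,\rho)/\ell$. If $D'_t$ is admissible, it tracks $S$ at scale $\theta\rho$ with error $C_0(\kappa E+\delta(\rho))$.
\end{prop}

\begin{proof}
Rescale so that $\theta\rho=1$, and write $E$ and $\delta$ for the rescaled values of $E$ and $\delta(\rho)$. By Lemma \ref{lem-close}, if $\eps_2$ is small and $\rho_*$ is large, then $u$ is as close as we like to $u_0$ on $\{|Y|\le3R,\ u_0\ge-4\}$. The function
\[
h(x)=u_\Gamma(x)-u(x,0)
\]
satisfies $|h|\le E$ where $|y|\le3.2R$ and $-4\le u_0\le-\frac18$. It is bounded in $C^6$ on a neighborhood of the set in Lemma \ref{lem-glue}. By interpolation $\|h\|_{C^3}\le C\sqrt E$ on that set. Let $D'_t$ be the flow that starts at time $-1$ from the domain of Lemma \ref{lem-glue}, and let $u'$ be its arrival time.

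By (i) and the avoidance principle,
\begin{equation}\label{eq-sandwich}
D_{t+E}\subset D'_t\subset D_{t-E}\qquad(-1\le t\le2).
\end{equation}
So $D'_t$ is confined at scale $1$, and $|u'-t|\le2E$ on $S\cap(Q_R\times[-\frac12,1])$.

Next we compare $D'_t$ with $\Gamma$. Consider the part of $\pd D'_t$ in $\{|Y|\le R,\ u_0\ge-\frac32\}$, for $-1\le t\le-\frac14$. By \eqref{eq-sandwich} we have $|u-t|\le E$ on it. So it stays away from $\{u_0=-\frac32\}$, and \eqref{eq-close} gives $|u_\Gamma-t|\le2E$ on it. At time $-1$, property (ii) gives
\[
|u_\Gamma+1|=|u(x,z)-u(x,0)|\le2\eta R\le\delta .
\]
We apply Lemma \ref{lem-comparison} to this smooth flow and the function $u_\Gamma$. The result is
\[
|u_\Gamma-u'|\le C(\delta+\kappa E)\quad\text{where }|Y|\le\tfrac34R,\ u_0\ge-\tfrac32,\ -1<u'\le-\tfrac14 .
\]
The set $S_{-1/2}\cap Q_{R/2}$ lies in this region, and $|u_\Gamma+\frac12|\le C\delta$ on it by \eqref{eq-delta}. Thus Lemma \ref{lem-forward} applies to $D'_t$ with $E_0=C(\delta+\kappa E)$ and $E_1=2E$.
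\end{proof}

\subsection{Proof of Proposition \ref{prop-track}}
Let $J$ be large, and put $\rho_j=\theta^{j-J}\bar\rho$ for $0\le j\le J$. Start with the flow of Lemma \ref{lem-start}, taking $\eta$ so small that $2\eta R\rho_0\le\delta(\bar\rho)$ and $2\eta\le1/\bar\rho$. Then apply Proposition \ref{prop-step} repeatedly.

As long as its hypotheses hold, \eqref{eq-choice} shows that the errors satisfy $e_{j+1}\le\theta^3e_j+C\delta(\rho_j)$. Since $\rho^{-2a}\delta$ is nonincreasing and $2a<1$, this gives
\begin{equation}\label{eq-ej}
e_j\le\theta^{3j}\eps\rho_0^2+C\delta(\rho_j).
\end{equation}
Writing $E_j=e_j+\Lambda\delta(\rho_j)$, we obtain
\[
\sum_j\sqrt{E_j/\rho_j^2}\le C\sqrt\eps+C\sqrt{\delta(\bar\rho)/\bar\rho^2}.
\]
The right side is as small as we like if $\eps$ is small and $\rho_*$ is large, independently of $J$. We choose $\ell$ last, so that the sum of the $J$ terms $C(n,\eta,\rho_j)/\ell$ is small as well. By induction, all the flows are admissible and all $J$ steps can be carried out.

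Finally, $\theta^{3J}\rho_0^2=\theta^J\bar\rho^2\le\delta(\bar\rho)$ for large $J$. So \eqref{eq-ej} gives $e_J\le C\delta(\bar\rho)$. \qed

\section{Decay of the oscillation}\label{sec-decay}

If $\delta$ is unbounded, so is the error in Proposition \ref{prop-track}. We now show that at smaller scales this error is mostly a constant time shift.

\begin{prop}\label{prop-decay}
There is $\eps_3>0$ with the following property. Let $D_t$ track $S$ at scale $\rho$ with error $e$, where $\theta^p\rho\ge\rho_*$ and $E:=e+\Lambda\delta(\rho)\le\eps_3\rho^2$. Then for some $s$ with $|s|\le E$, the flow $D_{t+s}$ tracks $S$ at scale $\theta^p\rho$ with error
\[
C_0\bigl((R\theta^p+\kappa)E+\delta(\rho)\bigr).
\]
\end{prop}

\begin{proof}
Rescale to $\rho=1$ and let $t'=-\theta^{2p}/2$. We claim that for some $|s|\le E$
\begin{equation}\label{eq-osc}
|u-s-t'|\le C_1R\theta^pE\quad\text{on }\Gamma_{t'}\cap\{|Y|\le R\theta^p\},
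\end{equation}
where $C_1=C_1(n)$ will be determined below.

Suppose the claim fails along a sequence in which $E\to0$ and the original scales tend to infinity. By Lemma \ref{lem-close}, in the region $|Y|\le2$, $-\frac15\le t\le t'$ the flows $\pd D_t$ and $\Gamma_t$ are given near the cylinder by radial graphs $r_D$ and $r_\Gamma$. Both converge smoothly to $\sqrt{2m|t|}$. On $\Gamma_t$ we have $|u-t|\le E$ and
\[
u-t=(1+o(1))\sqrt{2|t|/m}\;(r_D-r_\Gamma).
\]
The function $(r_D-r_\Gamma)/E$ solves a linear parabolic equation whose coefficients converge to those of $v_t=\Delta v+v/2|t|$ on the shrinking cylinder. By interior estimates, a subsequence of $(u-t)/E$ converges uniformly for $|Y|\le1$, $-\frac16\le t\le t'$, to a solution of
\[
\phi_t=\Delta_Y\phi+\frac1{2m|t|}\Delta_{S^m}\phi,\qquad|\phi|\le1 .
\]

The average $\bar\phi$ of $\phi$ over $S^m$ solves the heat equation in $Y$. Hence $|\nabla\bar\phi(\cdot,t')|\le C$ for $|Y|\le\frac12$. The first nonzero eigenvalue of $S^m$ is $m$, so
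\[
F(Y,t)=|t|^{-1/2}\,\|\phi-\bar\phi\|_{L^2(S^m)}
\]
is a nonnegative subsolution of the heat equation. Since $F\le C|t|^{-1/2}$, its space-time integral is at most $C$. The mean value inequality gives $F\le C$ for $|Y|\le\frac12$, $-\frac1{10}\le t\le t'$. Interior estimates at scale $\sqrt{|t'|}$ then give $|\phi-\bar\phi|\le C\theta^p$ at time $t'$, for $|Y|\le\frac14$. Therefore
\[
|\phi(Y,\omega,t')-\bar\phi(0,t')|\le CR\theta^p\qquad(|Y|\le R\theta^p\le\tfrac14).
\]
If $C_1>C$, then \eqref{eq-osc} holds with $s=E\bar\phi(0,t')$ far along the sequence. This contradiction proves the claim.

The flow $D_{t+s}$ has arrival time $u-s$. By Lemma \ref{lem-close} it is confined at scale $\theta^p$ if $\eps_3$ is small. By \eqref{eq-osc} and \eqref{eq-delta}, Lemma \ref{lem-forward} applies at this scale with $E_0=C_1R\theta^pE+\Lambda\delta$ and $E_1=2E$.
\end{proof}

\section{The limit flow}\label{sec-proofs}

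\subsection{Proof of Theorem \ref{thm-thin}}
Put $r_j=\theta^{-pj}\rho_*$. For large $I$, take the flow of Proposition \ref{prop-track} with $\bar\rho=r_I$. We apply Proposition \ref{prop-decay} at the scales $r_I,\dots,r_1$. By \eqref{eq-choice}, the errors satisfy
\[
e_{j-1}\le\theta^{\gamma p}e_j+C\delta(r_j).
\]
Since $\gamma>2a$, we get $e_j\le C'\delta(r_j)$ with $C'=C'(n,a)$. In particular the smallness hypothesis holds at every step if $\rho_*$ is large. The time shift at scale $r_j$ is at most $(C'+\Lambda)\delta(r_j)$. Let $u_I$ be the arrival time after all the shifts have been made. Then for $0\le j\le I$
\begin{equation}\label{eq-final}
|u_I-t|\le C''\sum_{i\le j}\delta(r_i)\quad\text{on }S\cap\bigl(Q_{Rr_j/4}\times[-\tfrac12r_j^2,r_j^2]\bigr),
\end{equation}
with $C''$ independent of $I$ and $j$. For $\delta=A\rho^{2a}$ and $a>0$, the right side is $O(r_j^{2a})$.

If $a=0$ we make no shifts. We take $\delta=A$ and let $u_I$ be given directly by Proposition \ref{prop-track}. Then \eqref{eq-final} holds with $CA$ on the right. In case (ii) we take instead constants $A_I\to0$, and scales $\bar\rho_I\to\infty$ above the corresponding thresholds. Then the right side of \eqref{eq-final} tends to $0$.

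In all cases, Lemma \ref{lem-close} and \eqref{eq-bounds} give $|D^2u_I|\le C$ on balls that exhaust $\R^{n+2}$. Fix a large $\rho$. The points of the sets $S_t$, $-2\rho^2\le t\le-\rho^2$, come within $o(\rho)$ of every point of a ball of radius $c\rho$, and $u_I$ is uniformly bounded on them. So $u_I$ and $\nabla u_I$ are uniformly bounded at the center of this ball. A subsequence therefore converges in $C^1_{\rm loc}$ to a function $u$ with $|D^2u|\le C$. The limit does not depend on $z$, and it satisfies the estimate claimed in the theorem.

It remains to show that $K_t=\{x:u(x)\ge t\}$ is a model flow. Let $\nabla u(X)\ne0$. The mean curvatures of the comparison flows at $X$ are bounded, and their initial times tend to $-\infty$. By (N3) they subconverge smoothly, up to time $u(X)$, to a noncollapsed flow of convex sets. Since $u_I\to u$ locally uniformly, this limit is $K_t\times\R$ for $t<u(X)$. The function $u$ is $C^1$ and nonconstant, so $u(X)$ can be taken arbitrarily close to $\sup u$. Thus $K_t$ is convex, noncollapsed and smooth until it becomes extinct. It sweeps out $\R^{n+1}$ because $u$ is finite everywhere.

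Finally, any blow-down limit of $\rho^{-2}u(\rho\,\cdot)$ equals $t$ on $\sqrt{|t|}\,\Sigma$, by the estimate on $S$. So it equals $u_0$. By the Hessian bound and (N2), the convergence is smooth away from the axis. \qed

\subsection{The distance between the sheets}
We return to $\R^{n+1}$. The next lemma rests on a familiar observation, used for instance in \cite{LW}: the gap between two disjoint sheets is a positive solution of a linear equation.

\begin{lemma}\label{lem-gap}
Let $r_1<r_2$ be the profiles of two disjoint cylindrical sheets. For every $a\in(0,\frac12)$ and every $L$,
\[
\sup_{|y|\le L\sqrt{|t|}}(r_2-r_1)=O(|t|^{a-1/2}).
\]
\end{lemma}

\begin{proof}
Let $\tau=-\log|t|$ and $v(y,\omega,\tau)=|t|^{-1/2}(r_2-r_1)(\sqrt{|t|}\,y,\omega,t)$. Then $v>0$ and $v_\tau=\mathcal L_\tau v$. As $\tau\to-\infty$, the coefficients of $\mathcal L_\tau$ converge locally smoothly to those of
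\[
\mathcal L=\Delta_y+\frac1{2m}\Delta_{S^m}-\frac y2\cdot\nabla_y+1 .
\]
Let $s=|y|^2/b^2$ and $\varphi=(1-s)^3$ for $|y|\le b$. We compute
\[
\mathcal L\varphi-(1-a)\varphi=a(1-s)^3+(1-s)^2\Bigl(3s-\frac{6k}{b^2}\Bigr)+\frac{24}{b^2}\,s(1-s).
\]
For large $b$ this is at least a positive multiple of $1-s$. On the other hand, $|(\mathcal L_\tau-\mathcal L)\varphi|\le o(1)(1-s)$. So $e^{(1-a)\tau}\varphi$ is a subsolution for $\tau\le\tau_0$, and it vanishes on $|y|=b$.

By the maximum principle, for $\tau\le\tau_0$,
\[
e^{(1-a)(\tau_0-\tau)}\min_{|y|\le b}v(\cdot,\tau)\le\max_\omega v(0,\omega,\tau_0).
\]
The parabolic Harnack inequality now gives $\sup_{|y|\le L}v(\cdot,\tau-1)=O(e^{(1-a)\tau})$, which is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{thm-main}}
Let $\Gamma$ be one of the sheets of $S$. By Lemma \ref{lem-gap}, the hypothesis of Theorem \ref{thm-thin} holds for every $a\in(0,\frac12)$. Fix $R$ and $p$ as for $a=\frac14$. For each $a'\in(0,\frac14]$ there is $A_{a'}\ge1$ such that \eqref{eq-delta} holds with $A_{a'}\rho^{2a'}$ in place of $\delta$, and with $\rho_*\ge1$ independent of $a'$. The function
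\[
\delta(\rho)=\inf_{a'}A_{a'}\rho^{2a'}
\]
is positive and nondecreasing, satisfies \eqref{eq-delta}, and $\rho^{-1/2}\delta$ is nonincreasing. We run the proof of Theorem \ref{thm-thin} with this $\delta$. The right side of \eqref{eq-final} is then $O(r_j^{2a'})$ for every $a'$. \qed

\subsection{Proof of Corollary \ref{cor}}
Near $\pd K_t$, in the parabolic region, $|\nabla u_K|$ is comparable to $\sqrt{|t|}$. This gives (i).

A compact model flow satisfies $\max_{K_t}|x|^2=(2+o(1))|t|\log|t|$. See \cite{ADS1,ADS2} for $k=1$, and \cite{DZ,BL2} in general. If $(x,t)\in S$ with $t\ll0$, then $x\in K_{t'}$, where
\[
|t'|=|t|+C_\eps(1+|x|^2+|t|)^\eps .
\]
Taking $\eps=\frac12$ and solving for $|x|$ gives (ii). \qed

\section{Constructing the glued domain}\label{sec-gluing}

It remains to prove Lemma \ref{lem-glue}.

\subsection{The deformation}
Put $Z=\eps_1/\eta\ge R$. Since $|\pd_zu|\le2\eta$, we have
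\begin{equation}\label{eq-long}
|u-u_0|\le7\eps_1\quad\text{on }U=\{|y|\le3R,\ |z|\le3Z,\ u_0\ge-4\}.
\end{equation}
In particular, $D_{-3}$ misses $U\cap\{u_0=-4\}$. By \eqref{eq-wall} and \eqref{eq-hessian}, $|D^2u|\le C$ on a neighborhood of fixed size of
\[
V=\{|y|\le2R,\ |z|\le2Z,\ -2\le u_0\le-\tfrac12\}.
\]
So $|\nabla u-\nabla u_0|\le C\sqrt{\eps_1}$ there. For small $\eps_1$ it follows that $c\le H\le C$ there, and that $u$ is bounded in $C^4$.

Choose a cut-off function $0\le\chi\le1$ that is supported in $V$ and equals $1$ where $|y|\le R$, $|z|\le Z$ and $-\frac32\le u_0\le-\frac34$. We may assume $\|\chi\|_{C^3}\le C$ and $|\pd_z\chi|\le C/Z$. Define
\[
v=u+\chi h,\qquad D'=\{v\ge-1\}.
\]
Properties (i) and (ii) are immediate.

In $V$, the boundaries $\pd D_{-1}$ and $\pd D'$ are radial graphs that differ by at most $C\eps$ in $C^2$. Outside $V$ they agree. Hence $D'=\Psi(D_{-1})$ for a diffeomorphism $\Psi$ supported in $V$ with $\|\Psi-\mathrm{id}\|_{C^2}\le C\eps$. Let $\nu'$ and $H'$ be the normal and the mean curvature of $\pd D'$. Then $H'\circ\Psi=(1+O(\eps))H$, and $H'=(1+O(\eps))/|\nabla v|$ in $V$.

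\subsection{Noncollapsing}
Let $X,X'\in\pd D_{-1}$. We have $|\Psi(X')-\Psi(X)|\ge(1-C\eps)|X'-X|$. In view of \eqref{eq-nc}, it suffices to show that
\begin{equation}\label{eq-twopoint}
\begin{split}
|\langle\Psi(X')-\Psi(X),\nu'(\Psi(X))\rangle|\le{}&(1+C\eps)\,|\langle X'-X,\nu(X)\rangle|\\
&+C\eps H(X)|X'-X|^2 .
\end{split}
\end{equation}
There is nothing to prove if neither point lies in $V$. Let $c_1=c_1(n)$ be small, and in particular smaller than the lower bound for $H$ in $V$.

Suppose first that $H(X)\ge c_1$. The vector $\nu'(\Psi(X))$ is the normalization of $D\Psi(X)^{-\top}\nu(X)$, so \eqref{eq-twopoint} follows from Taylor's formula for $\Psi$ at $X$.

Suppose next that $H(X)<c_1$ and $X'\in V$. Then $X\notin V$, and the left side of \eqref{eq-twopoint} is at most $|\langle X'-X,\nu(X)\rangle|+C\eps$. So it is enough to prove that
\[
H(X)|X'-X|^2\ge c_1 .
\]
Assume not. The interior tangent ball at $X$ of radius $r=\alpha/H(X)$ has $r\ge1/(2c_1)$. By \eqref{eq-nc}, its distance to $X'$ is at most $|X'-X|^2/r\le2c_1$.

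Since $m\ge1$, there is a unit vector $\xi$ in the $w$-space that is orthogonal to the line from the center of this ball to $X'$. Both points $X'\pm\xi$ are within $Cc_1$ of the ball. At one of them $u_0\le u_0(X')-1/2m$. If $c_1$ and $\eps_1$ are small, \eqref{eq-long} shows that the ball contains a point where $u<-1$. This is impossible, since the ball lies in $D_{-1}$.

Hence \eqref{eq-twopoint} holds in all cases, and $D'$ is $(\alpha-C\eps)$-noncollapsed.

\subsection{The slope in the $z$ direction}
We only need to check the other two conditions in \eqref{eq-adm} on $V$. Since $h$ does not depend on $z$,
\[
|\pd_zv-\pd_zu|\le CE/Z\le C\eps\eta .
\]
Together with $\nu'_z/H'=-(1+O(\eps))\,\pd_zv$, this gives $|\nu'_z|\le(\beta_1+C\eps)\eta H'$.

In terms of the arrival time, the last condition in \eqref{eq-adm} reads
\[
-\langle X+\ell\mathbf e_z,\nabla u\rangle+2u\ge\beta_2\eta\ell .
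\]
On $V$ the quantities $|X|$, $|u|$ and $|\nabla u|$ are bounded in terms of $n$ and $\eta$. So $-\pd_zu\ge\beta_2\eta-C(n,\eta)/\ell$ there, and the same inequality holds for $\nu'_z/H'$ with $\beta_2-C\eps$ in place of $\beta_2$. Consequently
\[
\langle X+\ell\mathbf e_z,\nu'\rangle-2H'\ge\Bigl(\beta_2-C\eps-\frac{C(n,\eta)}{\ell}\Bigr)\eta\ell H' .
\]
This proves (iii), and with it Lemma \ref{lem-glue}. \qed

\end{document}
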